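# The exact rank of random graphs with given degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the degree distributions for which a sparse random graph of minimum degree at least three has an invertible adjacency matrix with high probability. For arbitrary minimum degree we find the exact rational rank whenever Karp–Sipser leaf removal predicts its leading order, apart from critical cases. In the same regime, and for primes not dividing the g.c.d. of the degrees, we identify the limiting laws of the corank and of the odd Sylow subgroups of the cokernel.

MSC: 60B20, 15B52, 05C80

## 1. Introduction

### 1.1. Background and motivation

Consider a random matrix with prescribed numbers of non-zero entries in its rows and columns, bounded on average. Coja-Oghlan, Gao, Hahn-Klimroth, Lee, Müller and Rolvien [10] showed that a single inequality for an explicit function $\Phi$ essentially decides whether such a matrix has full row rank. They asked for an extension to symmetric matrices, and in particular to adjacency matrices of random graphs.

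For adjacency matrices the rank is well understood up to an error of $o(n)$ [5, 14, 15]. Exact results concern two families. Random regular graphs of degree at least three are non-singular by the work of Huang [16], Mészáros [21] and Nguyen and Wood [22]. For Poisson-type degrees, Ferber, Kwan, Sah and Sawhney [11] proved that the $k$-core of $G(n,c/n)$ is non-singular for $k\ge3$, and Glasgow, Kwan, Sah and Sawhney [12] found the exact real rank of $G(n,c/n)$ for $c\ne e$. The last paper notes that its method does not reach bounded degrees, and it raises the question of other fields.

We treat general degree distributions with finite variance. The answer is governed by the function $\Phi$ of [10]. One argument recovers these exact rank theorems and also gives the limiting law of the corank over finite fields, which is new even for $G(n,c/n)$.

### 1.2. Results

Let $\mathbf d\ge0$ be an integer-valued random variable with $\mathbb E[\mathbf d^2]<\infty$ and $\mathbb P[\mathbf d\ge3]>0$. Write $d$ for its mean, $D$ for its probability generating function and $\mathfrak d$ for the g.c.d. of its support. Degree sequences $(d_1,\dots,d_n)$ with even sums *converge to* $\mathbf d$ if

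$$\frac1n|\{v:d_v=k\}|\to\mathbb P[\mathbf d=k]\ \text{ for all }k,\qquad \frac1n\sum_vd_v^2\to\mathbb E[\mathbf d^2].\tag{1.1}$$

We assume (1.1) throughout. Let $\mathbb G$ be a uniformly random simple graph with these degrees and let $\mathbb A$ be its adjacency matrix. For $z\in[0,1]$ put

$$\psi(z)=1-D'(z)/d,\qquad \Phi(z)=D(\psi(z))+D(z)+(1-z)D'(z)-1.\tag{1.2}$$

This is the function of [10] with equal row and column distributions. We write $\operatorname{nul}$ for the dimension of the kernel, "w.h.p." for "with probability $1-o(1)$", and "tight" for "bounded in probability".

#### 1.2.1. Invertibility

If $\mathbf d\ge2$, then $\Phi(0)=\Phi(1)=0$.

**Theorem 1.1.** *Let $\mathbf d\ge3$. The matrix $\mathbb A$ is invertible over $\mathbb Q$ w.h.p., for all degree sequences of minimum degree at least three that converge to $\mathbf d$, if and only if*

$$\Phi(z)<0\qquad\text{for all }0<z<1.\tag{1.3}$$

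*If $\max\Phi>0$, then $\operatorname{nul}_{\mathbb Q}\mathbb A=\Omega(n)$ w.h.p. for all such sequences.*

#### 1.2.2. The exact rank

Vertices of degree at most two cause local dependencies. *Leaf removal* [18] repeatedly deletes a vertex of degree one together with its neighbour. It ends with some number $i$ of isolated vertices and a graph of minimum degree at least two, the *core*. Neither depends on the order of the deletions.

A *necklace* of a graph is a set of vertices of degree two that consists either of every second vertex of an even cycle, or of all vertices of an odd cycle. Alternating signs on a necklace of even size give an integer kernel vector. These are the special cycles of [12]. Modulo two, the indicator of every necklace is a kernel vector. We call all of these *necklace vectors*.

Let $s$ be the number of necklaces of even size in the core, and let $s_2$ be the number of all its necklaces. For odd primes $p$ put $s_p=s$.

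Let $\alpha$ be the least fixed point of $\psi\circ\psi$, and let $\beta=\psi(\alpha)\ge\alpha$. The general form of our condition is

$$\psi'(\alpha)\psi'(\beta)<1\qquad\text{and}\qquad\Phi(z)<\Phi(\alpha)\ \text{ for all }\alpha<z<\beta.\tag{1.4}$$

**Theorem 1.2.** *Assume (1.4). Then $s$ and $s_2$ are tight, and*

$$\operatorname{nul}_{\mathbb Q}\mathbb A=i+s\qquad\text{w.h.p.}$$

*Over every fixed field $\mathbb F$, the difference $\operatorname{nul}_{\mathbb F}\mathbb A-i$ is tight.*

*If instead $\psi'(\alpha)\psi'(\beta)<1$ and $\Phi(z)>\Phi(\alpha)$ for some $z\in(\alpha,\beta)$, then $\operatorname{nul}_{\mathbb Q}\mathbb A-i-s=\Omega(n)$ w.h.p.*

Twice the matching number lies between $\operatorname{rk}_{\mathbb F_2}\mathbb A$ and $n-i$. Under (1.4) it therefore approximates the rank over every field up to a tight error.

#### 1.2.3. Finite fields and the cokernel

If (1.4) holds and $\alpha=\beta$, the core consists of a few disjoint cycles. If $\alpha<\beta$, the core is large, and it produces the same algebraic fluctuations as a dense matrix. Write $\operatorname{cok}\mathbb A=\mathbb Z^n/\mathbb A\mathbb Z^n$ and $c_p=\prod_{\ell\ge1}(1-p^{1-2\ell})$.

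**Theorem 1.3.** *Assume (1.4) and $\alpha<\beta$. Let $p$ be a prime that does not divide $\mathfrak d$.*

*(i) Suppose that $p$ is odd. For every $k\ge0$,*

$$\mathbb P[\operatorname{nul}_{\mathbb F_p}\mathbb A=i+s+k]\to\frac{c_p}{\prod_{\ell=1}^k(p^\ell-1)}.\tag{1.5}$$

*The Sylow $p$-subgroup of the torsion part of $\operatorname{cok}\mathbb A$ is isomorphic to a given finite abelian $p$-group $\Gamma$ with probability tending to*

$$c_p\,\frac{|\{\text{symmetric perfect pairings }\Gamma\times\Gamma\to\mathbb C^*\}|}{|\Gamma|\,|\operatorname{Aut}\Gamma|}.\tag{1.6}$$

*For finitely many such primes these subgroups are asymptotically independent.*

*(ii) Suppose that $p=2$. For every $k\ge0$,*

$$\mathbb P[\operatorname{nul}_{\mathbb F_2}\mathbb A=i+s_2+k]=\frac{2^kc_2}{\prod_{\ell=1}^k(2^\ell-1)}\,\mathbb P[n-i-s_2\equiv k\bmod 2]+o(1).\tag{1.7}$$

By passing to subsequences, the theorems extend to random degree sequences that satisfy (1.1) in probability.

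### 1.3. Examples

**Example 1.4 (log-concave $D''$).** Suppose that $D''$ is log-concave on $(0,1)$, as in [5, 15], and let $z_0$ be the fixed point of $\psi$. Then (1.4) holds if $\alpha<\beta$, and more generally whenever $\psi'(z_0)\ne-1$.

To see this, put $h=\psi\circ\psi$. The function

$$(\log h')'(z)=\frac{D'''(z)}{D''(z)}-\frac{D''(z)}{d}\cdot\frac{D'''(\psi(z))}{D''(\psi(z))}$$

is strictly decreasing. If $\alpha<\beta$, then $h$ fixes $\alpha<z_0<\beta$. So $h'$ equals one exactly once in each of the two intervals between these points, and $h'(\alpha)<1$. By (3.2) below, $\Phi$ decreases on $(\alpha,z_0)$ and increases on $(z_0,\beta)$, while $\Phi(\alpha)=\Phi(\beta)$ by (3.3). If $\alpha=\beta$, then $h'(\alpha)\le1$ because $\alpha$ is the least fixed point.

**Example 1.5 (regular graphs and cores).** Example 1.4 covers constant degrees and Poisson laws conditioned on being at least $k\ge3$. Thus Theorem 1.1 contains the undirected non-singularity theorems of [11, 16, 21, 22]. It also covers any mixture of two consecutive degrees $k,k+1\ge3$. The equal mixture of three and four is used in [10] as an example in which the non-symmetric matrix does not have full row rank w.h.p. Its symmetric counterpart is invertible w.h.p.

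**Example 1.6 (Erdős–Rényi graphs).** Let $\mathbf d$ be Poisson with mean $c$. Then (1.4) holds for $c\ne e$, and $\alpha<\beta$ precisely when $c>e$. Theorem 1.2 recovers the formula of [12] for $G(n,c/n)$. For $c>e$, Theorem 1.3 applies to every prime.

**Example 1.7 (minimum degree three is not enough).** For $D(z)=\frac34z^3+\frac14z^{15}$ we have $\Phi(0.8)>0.01$. The nullity is therefore linear in $n$. Examples of this kind appear in [6].

## 2. Overview

For regular graphs one can compute the expected size of the kernel modulo a large prime $p$. This fails already for a mixture of the degrees three and four. With probability $e^{-O(n)}$ such a graph has a large unbalanced bipartite component, and this event contributes $p^{\Omega(n)}e^{-O(n)}$ to the expectation. The method of [10] does not apply directly either. A symmetric matrix lies at the critical point $\Phi(0)=\Phi(1)$, and its rows cannot be added separately from its columns.

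We show instead that every approximate solution of $\mathbb Ax=0$ is equidistributed on a coset of a subgroup. We apply this to the columns of a partial inverse of $\mathbb A$. After a bounded number of random switchings, the cokernel can then be read off a small, uniformly random matrix.

### 2.1. Passing to the core

Pivoting on a leaf and its neighbour deletes both from the adjacency matrix and changes nothing else. So the adjacency matrix $\mathbb A_0$ of the core satisfies

$$\operatorname{cok}\mathbb A\cong\mathbb Z^i\oplus\operatorname{cok}\mathbb A_0.\tag{2.1}$$

**Proposition 2.1.** *Suppose that $\psi'(\alpha)\psi'(\beta)<1$.*

*(i) If $\alpha=\beta$, then the order of the core is tight, and w.h.p. the core is a disjoint union of cycles.*

*(ii) If $\alpha<\beta$, then the core has linear order w.h.p. and is uniformly random given its degrees. These converge in probability to a variable $\mathbf d_0\ge2$ with $\mathbb P[\mathbf d_0\ge3]>0$ whose support has g.c.d. $\mathfrak d$. For some $C>0$, the functions (1.2) of $\mathbf d_0$ satisfy*

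$$\psi_0'(0)\psi_0'(1)=\psi'(\alpha)\psi'(\beta),\qquad\Phi_0(z)=C\big(\Phi(\alpha+(\beta-\alpha)z)-\Phi(\alpha)\big).$$

We may therefore concentrate on degree sequences with

$$\min_vd_v\ge2,\qquad\psi'(0)\psi'(1)<1.\tag{2.2}$$

### 2.2. Approximate kernel vectors

Let $\Gamma$ be a finite abelian group. Call $x\in\Gamma^n$ an *approximate kernel vector* if $\mathbb Ax$ has at most $\sqrt n$ non-zero coordinates. The *edge law* of $x$ is the distribution of $(x_u,x_v)$ for a uniformly random directed edge $(u,v)$.

**Proposition 2.2.** *Assume (1.3) and (2.2), and fix $\Gamma$ and $\varepsilon>0$. W.h.p. the edge law of every approximate kernel vector is within total variation distance $\varepsilon$ of the uniform law on $(c+\Lambda)^2$, for some subgroup $\Lambda\le\Gamma$ and some $c\in\Gamma$ with $\mathfrak dc\in\Lambda$.*

This is the main step. Its proof rests on an entropy inequality that turns a fractional matching into an upper bound on the number of solutions. Condition (1.3) supplies almost perfect matchings even after a few vertices have been deleted. That forces equality in the entropy inequality, and the equality cases are the stated laws.

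### 2.3. Sparse vectors

Proposition 2.2 allows vectors that vanish almost everywhere, so these need a separate argument. Let $N=\sum_vd_v$. Call $x$ *$\varepsilon$-sparse* if the degrees on its support sum to at most $\varepsilon N$.

**Proposition 2.3.** *Assume (2.2). The total size of the necklaces of $\mathbb G$ is tight, and w.h.p. they are pairwise disjoint.*

*Moreover, there is $\varepsilon_0>0$ with the following property. Fix a prime $p$, and let $X$ be the set of endpoints of a fixed number of independent uniformly random directed edges. W.h.p. every $\varepsilon_0$-sparse $x\in\mathbb F_p^n$ with $\operatorname{supp}(\mathbb Ax)\subseteq X$ lies in the span of the $s_p$ necklace vectors.*

### 2.4. Switchings

Combining the last two propositions with random switchings gives the following.

**Proposition 2.4.** *Assume (1.3) and (2.2).*

*(i) For every prime $p$, $\operatorname{nul}_{\mathbb F_p}\mathbb A$ is tight.*

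*(ii) Let $p\nmid\mathfrak d$ and $R=\mathbb Z/p^j\mathbb Z$, where $j=1$ if $p=2$. W.h.p. $\operatorname{cok}\mathbb A\otimes R\cong R^{s_p}\oplus C$ for a random module $C$. For odd $p$, this module has the same limiting law as the cokernel of a uniformly random symmetric $m\times m$ matrix over $R$, as $m\to\infty$. The modules for finitely many such primes are asymptotically independent. For $p=2$ the limiting law is that for alternating matrices with $m\equiv n-s_2\bmod2$.*

*Proof of Theorems 1.1–1.3.* The rank of $\mathbb A$ is at most the matching number of the bipartite double cover of $\mathbb G$. This cover has the same local limit as $\mathbb G$, so Theorem 3.1 below gives

$$\operatorname{nul}_{\mathbb Q}\mathbb A\ge n\max\Phi-o(n)\qquad\text{w.h.p.}\tag{2.3}$$

This proves the last assertion of Theorem 1.1. Applied to the core, together with Propositions 2.1 and 2.3, it also proves the last assertion of Theorem 1.2.

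Assume (1.4). A cycle has rational nullity two if its length is divisible by four, and zero otherwise. So if $\alpha=\beta$, Theorem 1.2 follows from (2.1) and Proposition 2.1(i).

If $\alpha<\beta$, then Propositions 2.3 and 2.4 apply to the core. With Fact 3.3 they give the tightness statements, (1.5) and (1.7). Write $\operatorname{cok}\mathbb A_0=\mathbb Z^s\oplus C'$, and let $p\nmid\mathfrak d$ be odd. Suppose that the $p$-group $\Gamma$ has exponent less than $p^j$. Then $C'/p^jC'\cong\Gamma$ holds exactly when $C'$ is finite with Sylow $p$-subgroup $\Gamma$. The probability of this event tends to (1.6). These limits sum to one, so $C'$ is finite w.h.p. This proves Theorems 1.2 and 1.3.

If all degrees are at least three, then $\alpha=0$, $\beta=1$, $\psi'(0)=0$ and $i=s=0$. Hence (1.3) is sufficient in Theorem 1.1.

It remains to prove necessity when $\max\Phi=\Phi(z)=0$ for some $z\in(0,1)$. Put $x=\psi(z)\in(0,1)$. By (3.2) we have $\psi(x)=z$. Hence the function $\Psi(\cdot,z)$ of Section 3 attains its minimum, zero, at $x$. Choose $k\ge3$ with $k(1-x)(1-z)>1$, and let $D_\varepsilon(t)=(1-\varepsilon)D(t)+\varepsilon t^k$. Since $\Psi$ is affine in $D$,

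$$\Phi_\varepsilon(z)\ge\varepsilon\big(k(1-\psi_\varepsilon(z))(1-z)-1\big)>0$$

for small $\varepsilon>0$. By (2.3), degree sequences converging to this perturbed law give singular matrices w.h.p. Letting $\varepsilon\to0$ slowly with $n$ yields such sequences converging to $\mathbf d$. ∎

### 2.5. Discussion and related work

The function $\Phi$ and its connection with matchings are due to Bordenave, Lelarge and Salez [5, 6]. The leading order of the rank over arbitrary fields was found in [9] for non-symmetric matrices. Van der Hofstad, Müller and Zhu obtained it for $G(n,c/n)$ [14] and for log-concave $D''$ [15]. The formula $i+s$ comes from [12]. The law (1.6) was identified in [8]. It was proved to be universal for dense symmetric matrices by Wood [23], and it appears for regular graphs in [21, 22].

Several of our tools have precedents. Comparing the entropies of stars and edges underlies the moment computations of [16, 21]. Conditioning on local neighbourhood types follows Bordenave and Caputo [4]; see also [2]. Testing solutions against a few extra vertices is in the spirit of the Aizenman–Sims–Starr scheme [1] and of the extra ternary rows in [10]. Switchings were used to bound the corank of regular digraphs in [19]. The main new ingredients are the weighted inequality of Lemma 5.1, its use to prove equidistribution, and the reduction to a uniform matrix in Section 7. No local limit theorem is needed.

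We do not determine the exact rank when (1.4) fails, for instance for $G(n,e/n)$. For primes dividing $\mathfrak d$ we prove only tightness.

### 2.6. Organisation

Section 3 collects the tools that we need. Sections 4–7 prove Propositions 2.1–2.4 in order.

## 3. Preliminaries

Give each vertex $v$ a list of $d_v$ half-edges and pair all half-edges uniformly at random. Call the resulting multigraph $\mathbf G$. A loop adds two to the diagonal of its adjacency matrix. The probability that $\mathbf G$ is simple is bounded away from zero [17], so statements that hold w.h.p. pass from $\mathbf G$ to $\mathbb G$.

The graph $\mathbf G$ converges locally in probability to the unimodular Galton–Watson tree with degree law $\mathbf d$ [13, Chapter 4]. If a fixed proportion of the vertices of each degree is marked in advance, the marks on the limiting tree are independent given the degrees. Balls of fixed radius around boundedly many random edges are disjoint trees w.h.p.

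By (1.1) the squared degrees are uniformly integrable, and $\max_v d_v=o(\sqrt n)$. The expected number of minimal connected subgraphs with two cycles and a given bounded number of edges is therefore

$$O\Big(n^{-3}\big(\textstyle\sum_vd_v^3\big)^2+n^{-2}\sum_vd_v^4\Big)=o(1).\tag{3.1}$$

For a graph $F$ let $\operatorname{def}F$ be the number of vertices missed by a maximum matching.

**Theorem 3.1** ([6, Theorems 1 and 2]). *Suppose that finite graphs $F_n$ converge locally to the unimodular Galton–Watson tree of a degree law with finite positive mean. Then $\operatorname{def}F_n/|V(F_n)|\to\max_{[0,1]}\Phi$, where $\Phi$ is the function (1.2) of that law.*

Differentiating (1.2) gives

$$\Phi'(z)=D''(z)\big(\psi(\psi(z))-z\big).\tag{3.2}$$

The symmetric function $\Psi(x,y)=D(x)+D(y)+d(1-x)(1-y)-1$ is convex in $y$, and $\partial_y\Psi$ vanishes when $x=\psi(y)$. Hence

$$\Phi(z)=\Psi(\psi(z),z)=\min_y\Psi(\psi(z),y)\le\Phi(\psi(z)).\tag{3.3}$$

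**Lemma 3.2.** *Assume (1.3) and (2.2). Let $\mathbf d_\delta\to\mathbf d$ in law and in second moment as $\delta\to0$. If $\mathbb P[\mathbf d_\delta=0]=O(\delta^2)$ and $\mathbb P[\mathbf d_\delta=1]=O(\delta)$, then $\max\Phi_\delta=O(\delta^2)$.*

*Proof.* We have $D_\delta\to D$ in $C^2[0,1]$. By (1.3), maximisers of $\Phi_\delta$ accumulate only at $0$ and $1$. By (3.3) we may choose maximisers that tend to $0$.

Now $\psi_\delta(\psi_\delta(0))=O(\delta)$. By (2.2), the derivative of $\psi_\delta\circ\psi_\delta$ is at most $1-c$ on a fixed neighbourhood of $0$, for some $c>0$. On that neighbourhood (3.2) gives $\Phi_\delta'(z)\le C(C\delta-cz)_+$. Hence $\max\Phi_\delta\le\Phi_\delta(0)+O(\delta^2)$. Finally, expanding $D_\delta$ at $1$ gives

$$\Phi_\delta(0)=\mathbb P[\mathbf d_\delta=0]+O(\mathbb P[\mathbf d_\delta=1]^2).\qquad∎$$

**Fact 3.3** ([8, 20]). *Let $m\to\infty$. For odd $p$, the cokernel of a Haar random symmetric $m\times m$ matrix over $\mathbb Z_p$ converges in law to the probability distribution (1.6), and its nullity modulo $p$ converges to (1.5). For $m\equiv k\bmod2$, a uniformly random alternating matrix over $\mathbb F_2$ has nullity $k$ with probability tending to the fraction in (1.7).*

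We also use the fact that a matrix has the same cokernel as the Schur complement of any invertible principal block. Entropy is denoted by $H$.

## 4. Proof of Proposition 2.1

Replacing the core by another graph with the same vertices and degrees does not affect leaf removal. This proves the uniformity statement. For the rest we work with $\mathbf G$.

### 4.1. A bounded number of rounds

We use the recursion of Karp and Sipser [18]. In one round, delete all leaves, their neighbours and the resulting isolated vertices. Let $\mathbf G_t$ be the graph after $t$ rounds. Given its degrees, it is again a uniform pairing.

The *inputs* of a directed edge $u\to v$ are the other edges at $u$, directed towards $u$. Put $\mathcal L_0=\mathcal M_0=\emptyset$. Let $\mathcal L_t$ consist of the directed edges with all inputs in $\mathcal M_{t-1}$, and let $\mathcal M_t$ consist of those with some input in $\mathcal L_t$. By induction these sets increase and remain disjoint.

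An edge survives $t$ rounds exactly when neither orientation lies in $\mathcal L_t\cup\mathcal M_t$. Indeed, assume this for $t-1$ and let $uv$ survive $t-1$ rounds. Another edge $uw$ then survives $t-1$ rounds exactly when $w\to u\notin\mathcal M_{t-1}$. So $u$ is a leaf of $\mathbf G_{t-1}$ exactly when $u\to v\in\mathcal L_t$. Likewise, $u$ has a leaf neighbour other than $v$ exactly when $u\to v\in\mathcal M_t$.

By local convergence, $\mathcal M_t$ and $\mathcal L_t$ have limiting densities $\alpha_t$ and $1-\beta_t$, where

$$\alpha_0=0,\qquad\beta_t=\psi(\alpha_{t-1}),\qquad\alpha_t=\psi(\beta_t).$$

Thus $\alpha_t\uparrow\alpha$, $\beta_t\downarrow\beta$ and $u_t:=\beta_t-\alpha_t>0$. Up to $o(n)$, the total degree of $\mathbf G_t$ is $du_t^2n$. For $k\ge2$ it has $nu_t^kD^{(k)}(\alpha_t)/k!$ vertices of degree $k$, and hence it has $du_t(\beta_t-\beta_{t+1})n$ leaves.

Consequently, a random half-edge of $\mathbf G_t$ lies at a vertex of degree two with limiting probability $|\psi'(\alpha_t)|$. The limiting mean number of other half-edges at its vertex is $|\psi'(\beta_t)|$.

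### 4.2. The case $\alpha=\beta$

Fix $t$ and $\lambda$ with $|\psi'(\beta_t)|<\lambda<1$. For $\ell\le\lceil\log^2n\rceil$, the expected numbers of paths and cycles of length $\ell$ in $\mathbf G_t$, given typical degrees, are $O(n\lambda^\ell)$ and $O(\lambda^\ell)$. So w.h.p. there is no path of length $\lceil\log^2n\rceil$, and the total length of the cycles is tight. The same geometric decay lets us sum (3.1) over the remaining lengths. Thus w.h.p. no component has two cycles, which proves (i).

### 4.3. The case $\alpha<\beta$

Let $t\to\infty$ slowly and put $u=\beta-\alpha$. Then $\mathbf G_t$ has linear order and $o(n)$ leaves. Its limiting degree law $\mathbf d_0$ has generating function proportional to

$$D(\alpha+uz)-D(\alpha)-uzD'(\alpha).\tag{4.1}$$

Choose $\rho>|\psi'(\alpha)|$ and $\lambda>|\psi'(\beta)|$ with $\rho\lambda<1$. We finish leaf removal while exposing one pair at a time. If no half-edge is *pending*, take a leaf, expose its neighbour, delete both, and declare the other half-edges of the neighbour pending. Otherwise expose the partner of a pending half-edge and delete that pair.

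Let $Q$ be the number of leaves plus $\rho$ times the number of pending half-edges. Consider the first $\varepsilon n$ steps, for a small fixed $\varepsilon>0$. A step of the first kind changes $Q$ by at most $-1+\rho\lambda$ in expectation. A step of the second kind changes it by at most $-\rho+|\psi'(\alpha)|+O(\varepsilon)$ in expectation. Both drifts are negative and initially $Q=o(n)$. By optional stopping, the process ends after $o(n)$ steps w.h.p. So the core also has the limiting law (4.1). Second moments converge by uniform integrability.

From (4.1) we get $\psi_0(z)=(\psi(\alpha+uz)-\alpha)/u$. Together with (3.2) and $\Phi_0(0)=0$, this gives both identities in (ii). If $\mathbb P[\mathbf d=1]>0$, then $\alpha>0$ and $\mathbf d_0$ takes the values two and three, so both g.c.d.s equal one. Otherwise $\alpha=0$, $\beta=1$, and $\mathbf d_0$ is $\mathbf d$ conditioned on being positive. ∎

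## 5. Proof of Proposition 2.2

### 5.1. An entropy inequality

Let $(X,Y)$ have law $\nu$ on $\Gamma^2$, and let $\nu^\top$ be the law of $(Y,X)$. For $0\le w\le1$ define

$$\kappa(\nu)=\tfrac12\big(H(Y)+H(Y\mid X)\big),\qquad\kappa_w(\nu)=(1-w)\kappa(\nu)+w\kappa(\nu^\top).$$

These functions are concave in $\nu$, take values in $[0,\log|\Gamma|]$, and satisfy

$$\kappa_w(\nu)+\kappa_w(\nu^\top)=H(\nu).\tag{5.1}$$

**Lemma 5.1.** *Let $X,Y_1,\dots,Y_k$ be $\Gamma$-valued random variables with $\sum_hY_h$ constant. Let $\nu_h$ be the law of $(X,Y_h)$. If $w_0,w_1,\dots,w_k\ge0$ sum to one, then*

$$H(X,Y_1,\dots,Y_k)\le\sum_{h=1}^k\kappa_{w_h}(\nu_h)+w_0\log|\Gamma|.$$

*Proof.* Each $Y_j$ is determined by the other $Y_h$. The joint entropy is therefore at most each of

$$H(X)+\sum_{h\ne j}H(Y_h\mid X)\qquad\text{and}\qquad H(X\mid Y_j)+\sum_{h\ne j}H(Y_h).\tag{5.2}$$

The mean of these bounds is $\kappa(\nu_j^\top)+\sum_{h\ne j}\kappa(\nu_h)$. Omitting no index gives the bound $\log|\Gamma|+\sum_h\kappa(\nu_h)$. Average these $k+1$ bounds with the given weights. ∎

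### 5.2. Counting solutions with cavities

Consider at most $n$ vertices with uniformly integrable degrees. Leave a prescribed set $T$ of half-edges unpaired, and pair the others uniformly to obtain a multigraph $F$. Let $U$ be the set of vertices that carry a half-edge of $T$. Write $v(h)$ for the vertex of the half-edge $h$.

A *labelling* assigns $x_v\in\Gamma$ to each vertex and $y_h\in\Gamma$ to each half-edge. It is *consistent* if $y_h=x_{v(h')}$ whenever $h$ is paired with $h'$. Its *residue* at $v$ is $\sum_{v(h)=v}y_h$. Let $Z(\nu)$ count the consistent labellings with at most $\sqrt n$ non-zero residues for which $(x_{v(h)},y_h)_{h\in T}$ has empirical law $\nu$.

**Lemma 5.2.** *W.h.p., simultaneously for all $\nu$,*

$$\log Z(\nu)\le|T|\min\{\kappa(\nu),\kappa(\nu^\top)\}+\big(\operatorname{def}F+\operatorname{def}(F-U)+|T|-|U|\big)\log|\Gamma|+o(n).$$

*Proof.* Fix a small $\xi>0$.

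*Reduction to bounded degrees.* Choose $\Delta$ so that the vertices with more than $\Delta$ half-edges carry at most $\xi n$ half-edges in total. Split each such vertex into vertices with one half-edge each. Consistent labellings lift injectively, with at most $2\xi n$ non-zero residues. The number of vertices and the claimed bound change by $O(\xi n)$.

There are at most $\exp(O(\xi\log(1/\xi))n)$ possible residue vectors. It therefore suffices to treat degrees at most $\Delta$ and to bound the expected count for each residue vector, with an error $O(\xi n)$ in the exponent.

*A fractional matching.* We prove the bounds with $\kappa(\nu)$ and $\kappa(\nu^\top)$ separately. For the first, put $F'=F$ and give weight zero to all of $T$. For the second, put $F'=F-U$, give weight one to one half-edge of $T$ at each vertex of $U$, and give weight zero to the rest of $T$. Edges outside $F'$ get weight zero.

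For $w\in[0,1]^{E(F')}$ let $\ell_v$ be the sum of the weights at $v$, with loops counted twice. The concave function

$$f(w)=2\sum_ew_e-\frac1{2\xi}\sum_v(\ell_v-1)_+^2$$

has maximum at least $|V(F')|-\operatorname{def}F'$. Its gradient is $L$-Lipschitz with $L=2\Delta/\xi$. Run projected gradient ascent from $w=0$ with step size $1/L$. After $t$ steps the value is within $L|E(F')|/(2t)$ of the maximum [3, Theorem 3.1]. Choose a constant $t$ that makes this gap at most $\xi n$.

Now divide the weight of each edge $uv$ by $\max\{1,\ell_u,\ell_v\}$. This lowers $2\sum_ew_e$ by at most

$$2\sum_v(\ell_v-1)_+\le\frac1{2\xi}\sum_v(\ell_v-1)_+^2+2\xi|V(F')|.$$

Give each paired half-edge the weight of its edge. The weights at each vertex of $F$ now sum to at most one, and

$$\sum_v\Big(1-\sum_{v(h)=v}w_h\Big)\le\operatorname{def}F'+O(\xi n).\tag{5.3}$$

*Conditioning.* Let $c_0(v)$ record the degree of $v$ and whether $v\in U$. Let $c_{j+1}(v)$ record $c_j(v)$ and the multiset of the values of $c_j$ at its neighbours. Give a half-edge $h$ with partner $h'$ the *colour* $(c_{t+1}(v(h)),c_{t+1}(v(h')))$. Give all of $T$ one further colour.

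Each gradient step at an edge uses only the weights at its endpoints. Hence the final weight of a paired half-edge is a function of its colour, and this function is unchanged when the two entries are swapped.

Condition on the colours of all half-edges. Every pairing that joins each colour $\gamma=(c,c')$ to $\bar\gamma=(c',c)$ reproduces the values $c_j$ for $j\le t+1$, by induction on $j$. The conditional pairing is therefore uniform among these pairings.

*The first moment.* Fix a residue vector. The *type* of a vertex consists of its residue and the list of the colours and weights of its half-edges. There are boundedly many types. Let $n_\tau$ vertices have type $\tau$, and let $N_\gamma$ paired half-edges have colour $\gamma$.

Specify for each $\tau$ the empirical law $\mu_\tau$ of $(x_v,(y_h)_{v(h)=v})$. There are $n^{O(1)}$ choices, and each is realised by at most $\exp(\sum_\tau n_\tau H(\mu_\tau))$ labellings. The choice determines $\nu$. It also determines the law $\nu_\gamma$ of $(x_{v(h)},y_h)$ on each colour $\gamma$.

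Consistency requires $\nu_{\bar\gamma}=\nu_\gamma^\top$. In that case Stirling's formula bounds its probability by

$$n^{O(1)}\exp\Big(-\frac12\sum_\gamma N_\gamma H(\nu_\gamma)\Big).\tag{5.4}$$

Apply Lemma 5.1 to each $\mu_\tau$ and sum over the vertices. By concavity and (5.1), the paired half-edges contribute at most

$$\sum_\gamma N_\gamma\kappa_{w_\gamma}(\nu_\gamma)=\frac12\sum_\gamma N_\gamma H(\nu_\gamma).$$

This cancels the exponent in (5.4). Again by concavity, $T$ contributes at most $|T|\kappa(\nu)$ in the first case. In the second it contributes at most $|T|\kappa(\nu^\top)+(|T|-|U|)\log|\Gamma|$. The remaining terms are bounded by (5.3).

Sum over the residue vectors, apply Markov's inequality and a union bound over the polynomially many $\nu$, and let $\xi\to0$. ∎

### 5.3. Removing a few vertices

We work with $\mathbf G$. For $x\in\Gamma^n$ and $k\in\operatorname{supp}\mathbf d$, pick a random vertex of degree $k$. Let $X$ be its value, let $Y_1,\dots,Y_k$ be the values at its neighbours, and let $\mu_k$ be the law of this tuple. The *profile* $\mu=(\mu_k)_k$ lies in a compact product space.

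Write $\nu_{k,h}$ for the law of $(X,Y_h)$ and $\nu_k$ for its average over $h$. Up to $o(1)$, the edge law of $x$ equals

$$\nu(\mu)=\sum_k\frac{k\,\mathbb P[\mathbf d=k]}d\,\nu_k,$$

which is continuous in $\mu$.

Call $\mu$ *attainable* if, for each of its neighbourhoods, the probability that some approximate kernel vector has its profile there does not tend to zero. By compactness it suffices to show that $\nu(\mu)$ has the form stated in Proposition 2.2 for every attainable $\mu$. For such $\mu$, the law $\nu(\mu)$ is symmetric, and $\sum_hY_h=0$ almost surely under each $\mu_k$.

**Lemma 5.3.** *Let $\mu$ be attainable and let $S\subseteq\operatorname{supp}\mathbf d$ be finite and non-empty. Put $K=\sum_{k\in S}k$ and $\bar\nu=K^{-1}\sum_{k\in S}k\nu_k$. Then*

$$\sum_{k\in S}H(\mu_k)\ge K\max\{\kappa(\bar\nu),\kappa(\bar\nu^\top)\}.$$

*Proof.* Suppose that the left side is smaller by $3\xi>0$. For a small $\delta>0$, let $W$ consist of $\lfloor\delta n\rfloor$ random vertices of each degree in $S$.

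If $\mathbf G$ has an approximate kernel vector with profile near $\mu$, choose one before sampling $W$. Its empirical laws on $W$ are then near $(\mu_k)_{k\in S}$ w.h.p. To reach a contradiction, we fix $W$ and show that w.h.p. no approximate kernel vector has such laws on $W$.

Expose the edges inside $W$, the set $T$ of half-edges outside $W$ whose partners lie in $W$, and the graph $F=\mathbf G-W$. The remaining half-edges of $W$ are joined to $T$ by a uniform bijection. Define $U$ as in Section 5.2, and put

$$D_-(z)=D(z)-\delta\sum_{k\in S}z^k,\qquad\eta=\frac{K\delta}d,\qquad\theta=\frac{D_-'(1-\eta)}{D_-'(1)}=1-O(\delta).$$

Both $F$ and $F-U$ are uniform pairings given their degrees. By local convergence, the generating functions of their limiting degree laws are proportional to

$$D_-\big(\eta+(1-\eta)z\big)\qquad\text{and}\qquad D_-\big((1-\eta)(1-\theta+\theta z)\big).$$

Since $\mathbf d\ge2$, both laws satisfy the hypotheses of Lemma 3.2. So Theorem 3.1 gives $\operatorname{def}F+\operatorname{def}(F-U)=O(\delta^2n)$ w.h.p. Also, $|T|/n\to\eta D_-'(1)$ and $|U|/n\to D_-(1)-D_-(1-\eta)$ in probability. Thus w.h.p.

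$$|T|=K\delta n+O(\delta^2n),\qquad|T|-|U|=O(\delta^2n).$$

Take the neighbourhood of $\mu$ small enough. Then at most $\exp(\delta n(\sum_{k\in S}H(\mu_k)+\xi))$ labellings of $W$ and its half-edges have the empirical laws in question. Each induces on the $|T|$ outgoing half-edges a law $\nu'$, which is as close to $\bar\nu$ as we wish if $\delta$ and the neighbourhood are small.

Such a labelling must be combined with one of the $Z(\nu'^\top)$ labellings of $F$. The bijection is consistent with a given combination with probability at most $n^{O(1)}e^{-|T|H(\nu')}$. By Lemma 5.2 and (5.1), w.h.p. for all $\nu'$,

$$Z(\nu'^\top)e^{-|T|H(\nu')}\le\exp\big(-|T|\max\{\kappa(\nu'),\kappa(\nu'^\top)\}+O(\delta^2n)\big).$$

The conditional expected number of vectors in question is therefore at most $\exp(-\xi\delta n+O(\delta^2n))$. This tends to zero for small $\delta$. ∎

### 5.4. The equality cases

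Let $\mu$ be attainable. Apply Lemma 5.3 with $S=\{k\}$, then Lemma 5.1 with $w_1=\dots=w_k=1/k$, and then concavity:

$$k\max\{\kappa(\nu_k),\kappa(\nu_k^\top)\}\le H(\mu_k)\le\sum_h\kappa_{1/k}(\nu_{k,h})\le(k-1)\kappa(\nu_k)+\kappa(\nu_k^\top).$$

Equality must hold throughout. As $k\ge2$, this gives $\kappa(\nu_k)=\kappa(\nu_k^\top)$, and so

$$H(\mu_k)=\frac k2H(\nu_k).\tag{5.5}$$

The function $k\kappa_{1/k}=(k-2)\kappa+H$ is strictly concave, so $\nu_{k,h}=\nu_k$ for all $h$.

Next take $S=\{k,l\}$. Lemma 5.3, (5.1) and (5.5) give $kH(\nu_k)+lH(\nu_l)\ge(k+l)H(\bar\nu)$. Strict concavity forces $\nu_k=\nu_l$. Hence every $\nu_{k,h}$ equals the symmetric law $\nu(\mu)$. Let $\pi$ be its marginal and $I$ its mutual information.

Choose $k\ge3$ in the support of $\mathbf d$. By (5.5) and the first bound in (5.2),

$$kH(\pi)-\frac k2I=H(\mu_k)\le kH(\pi)-(k-1)I.$$

So $I=0$ and $\nu(\mu)=\pi\otimes\pi$. Moreover $H(\mu_k)=kH(\pi)$, so $X,Y_1,\dots,Y_{k-1}$ are independent. Consequently

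$$H(\pi)=H(Y_k)=H(Y_1+\dots+Y_{k-1})\ge H(Y_1+Y_2)\ge H(Y_1+Y_2\mid Y_2)=H(\pi).$$

Thus $Y_1+Y_2$ is independent of $Y_2$. This means that $\pi$ is invariant under translation by differences of points in its support. So $\pi$ is uniform on a coset $c+\Lambda$. Finally, $\sum_hY_h=0$ gives $kc\in\Lambda$ for every $k\in\operatorname{supp}\mathbf d$, and hence $\mathfrak dc\in\Lambda$. ∎

## 6. Proof of Proposition 2.3

Call a vertex set $S$ *closed* if no vertex outside $X$ has exactly one half-edge whose partner lies at $S$. The support of any $x$ with $\operatorname{supp}(\mathbb Ax)\subseteq X$ is closed.

### 6.1. A first moment bound

Condition on the sampled edges of $\mathbf G$ and remove their half-edges. In this subsection $N$ denotes the number of remaining half-edges. The degrees in $X$ are tight, so we may assume that they are bounded.

We have $|\psi'(0)|=2\mathbb P[\mathbf d=2]/d$ and $|\psi'(1)|=\mathbb E[\mathbf d(\mathbf d-1)]/d\ge1$. Choose $\rho>|\psi'(0)|$ and $\lambda>|\psi'(1)|$ with $\rho\lambda<1$. In particular $\rho<1$.

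Let $P$ be the set of remaining half-edges at $S$, and let $Q$ be the set of their partners. Put $a=|P\setminus Q|=|Q\setminus P|$, $b=|P\cap Q|$ and $t=a+b$. Suppose that $t\le\varepsilon N$. Given $S$, a particular set $Q$ occurs with probability at most

$$a!\,(b-1)!!\,(N-2t)^{-a-b/2}.\tag{6.1}$$

To count the pairs $(S,Q)$ with $S$ closed, give weights $\sigma,\tau,\omega$ to the half-edges in $P\setminus Q$, $Q\setminus P$ and $P\cap Q$, respectively. A vertex of degree $k$ outside $X$ has generating function

$$f_k=\big((1+\tau)^k-k\tau\big)+\big((\sigma+\omega)^k-k\sigma^{k-1}\omega\big).$$

For weights at most one, the vertices of $X$ contribute a bounded factor. So the number of pairs is

$$O\Big((\sigma\tau)^{-a}\omega^{-b}\prod_{v\notin X}f_{d_v}\Big),\tag{6.2}$$

with the convention $0^0=1$. Choose

$$\sigma^2=\sqrt{\lambda/\rho}\;a/N,\qquad\tau^2=\sqrt{\rho/\lambda}\;a/N,\qquad\omega^2=b/N.$$

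The second bracket in $f_k$ equals $\sigma^2+\omega^2$ for $k=2$. For $k\ge3$ and small $\varepsilon$ it is at most $(\sigma+\omega)^3$. The first bracket is at least one, and its logarithm is at most

$$\min\Big\{k\tau,\binom k2\tau^2e^{k\tau}\Big\}\le2k^2\tau^2.$$

By uniform integrability of the squared degrees, for small $\varepsilon$ and large $n$ we obtain

$$\sum_{v\notin X}\log f_{d_v}\le\frac N2(\lambda\tau^2+\rho\sigma^2+\rho\omega^2)+O(\sqrt\varepsilon\,t)=\sqrt{\rho\lambda}\,a+\frac{\rho b}2+O(\sqrt\varepsilon\,t).$$

By Stirling's formula, the product of (6.1) and (6.2) is at most

$$O(\sqrt{t+1})\exp\Big(-(1-\sqrt{\rho\lambda})a-\frac{1-\rho}2b+O(\sqrt\varepsilon\,t)\Big).$$

Hence there are $\varepsilon,c>0$, independent of $X$, such that

$$\mathbb E\big[\text{number of closed sets with }t\text{ remaining half-edges}\big]=O(e^{-ct})\qquad(t\le\varepsilon N).\tag{6.3}$$

Put $\varepsilon_0=\varepsilon/2$.

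### 6.2. Closed sets of bounded size

By (6.3) it suffices to treat vectors $x$ whose support $S$ has total degree at most a fixed constant. Form the bipartite graph $\mathcal H$ with an edge between $(u,0)$ and $(v,1)$ whenever $u\in S$ and $uv\in E(\mathbb G)$. Its projection to $\mathbb G$ is locally injective. Since all degrees are at least two and $S$ is closed, the leaves of $\mathcal H$ lie in $X\times\{1\}$.

Suppose that the image of a component meets $X$. W.h.p. this image lies in a tree around a single sampled edge $uv$. The component is then a tree, and its leaves must be $(u,1)$ and $(v,1)$. The path between them has even length, whereas $u$ and $v$ are adjacent in a tree. This is impossible.

So every component has minimum degree at least two. By (3.1) its image is w.h.p. a cycle. Local injectivity shows that the component is itself a cycle, and that its vertices in $S$ form a necklace. The equations $\mathbb Ax=0$ along the component say that consecutive values of $x$ sum to zero. Thus $x$ is a combination of necklace vectors.

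### 6.3. Necklaces

Let $\ell=\lceil\log^2n\rceil$. A necklace with more than $3\ell$ vertices yields a path $v_0u_1v_1\cdots u_\ell v_\ell$ in which every $u_j$ has degree two. The expected number of such paths is $O(n(\rho\lambda)^\ell)=o(1)$. Smaller necklaces are closed sets for $X=\emptyset$, so their total size is tight by (6.3). By (3.1) they are pairwise disjoint w.h.p. ∎

## 7. Proof of Proposition 2.4

### 7.1. The switching

Sample independent uniformly random directed edges $(u_1,v_1),\dots,(u_{2r},v_{2r})$ of $\mathbb G$, and let $X$ be their set of endpoints. W.h.p. the $4r$ endpoints are distinct and span no further edges. In that case exchange $v_{2\ell-1}$ and $v_{2\ell}$ in these edges for every $\ell\le r$, and call the result $\mathbb G'$. Otherwise put $\mathbb G'=\mathbb G$.

This operation is an involution on graphs with a list of directed edges. Hence $(\mathbb G,\mathbb G')$ is exchangeable.

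Write $e_v$ for the standard basis vectors, and put $f_\ell=e_{u_{2\ell-1}}-e_{u_{2\ell}}$ and $f'_\ell=e_{v_{2\ell-1}}-e_{v_{2\ell}}$. W.h.p. the adjacency matrix of $\mathbb G'$ is

$$\mathbb A'=\mathbb A-\sum_{\ell\le r}\big(f_\ell f_\ell'^\top+f'_\ell f_\ell^\top\big)=\mathbb A-BJB^\top.\tag{7.1}$$

Here $B$ has columns $f_1,f'_1,\dots,f_r,f'_r$, and $J=J^{-1}$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

W.h.p. the necklaces of $\mathbb G$ avoid $X$ and therefore survive. By exchangeability, $s_p(\mathbb G')=s_p(\mathbb G)$ w.h.p.

### 7.2. Tightness

Take $r=1$, and let $k,k'$ be the nullities of $\mathbb A,\mathbb A'$ over $\mathbb F_p$. Fix $K$ and suppose that $k\ge s_p+K$. Choose $K$ kernel vectors that are independent modulo the necklace vectors, and regard them as one vector $x$ with values in $\mathbb F_p^K$.

By Proposition 2.2, w.h.p. the edge law of $x$ is within $o(1)$ of the uniform law on some $(c+\Lambda)^2$. The codimension of $\Lambda$ is at most one. Otherwise a non-zero functional would vanish on $c+\Lambda$ and give a sparse kernel vector excluded by Proposition 2.3.

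So $x_{u_1}-x_{u_2}$ and $x_{v_1}-x_{v_2}$ are linearly independent with probability at least $1-2p^{2-K}-o(1)$. In that case $f_1$ and $f'_1$ are independent as functionals on $\ker\mathbb A$. If $\mathbb A'w=0$, then

$$\mathbb Aw=(f_1'^\top w)f_1+(f_1^\top w)f'_1.$$

The left side annihilates $\ker\mathbb A$, so both coefficients vanish. Hence $k'=k-2$.

Since $s_p$ is tight, for each $\xi>0$ there is $M$ with $\mathbb P[k\ge M,\ k'\ge k]\le\xi$ for large $n$. As $|k-k'|\le2$, exchangeability gives

$$\mathbb P[k\ge M+2]\le\xi+\mathbb P[k'\ge M,\ k>k']\le2\xi.$$

This proves (i).

### 7.3. A partial inverse

Let $p\nmid\mathfrak d$ and let $R$ be as in (ii). Fix $\xi>0$. By (i), choose $k_0$ such that $\operatorname{nul}_{\mathbb F_p}\mathbb A\le k_0$ with probability at least $1-\xi$. Sample $r_0$ auxiliary directed edges, where $p^{k_0}(1-\varepsilon_0)^{r_0}<\xi$, and let $X_0$ be their set of endpoints.

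By Proposition 2.3, the following holds outside an event of probability $2\xi+o(1)$. The necklaces are disjoint and avoid $X_0$, and every kernel vector modulo $p$ outside the span of the necklace vectors is non-zero somewhere on $X_0$.

Let $Z_1$ contain one vertex from each of the $s_p$ relevant necklaces. We can then choose $Z_0\subseteq X_0$ so that restriction to $Z=Z_0\cup Z_1$ is a bijection from the kernel onto $\mathbb F_p^Z$. Put $a=|Z_0|\le k_0$.

Modulo $p$, the columns outside $Z$ form a basis of the column space, and by symmetry the same holds for the rows. So the principal submatrix on the complement of $Z$ is invertible over $R$. Let $g$ be its inverse, padded with zeros to an $n\times n$ matrix. Denote the columns of $g$ by $g_w$, and put

$$y_z=e_z-g\mathbb Ae_z\qquad(z\in Z).$$

The vectors $\mathbb Ay_z$ for $z\in Z$, and $\mathbb Ag_w-e_w$ for $w\notin Z$, are supported on $Z$. Modulo $p$, the $y_z$ form a basis of the kernel. For $z\in Z_1$, the vector $y_z$ is the necklace vector through $z$, up to sign.

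Now sample the $2r$ switching edges, with $r\ge2$. The *label* of a directed edge $(u,v)$ consists of $g_{uu},g_{uv},g_{vv}$ and the values $y_z(u),y_z(v)$ for $z\in Z_0$. The *cross entries* are the $g_{ww'}=g_{w'w}$ with $w,w'$ on different sampled edges.

**Lemma 7.1.** *Outside a further event of probability $o(1)$, the following holds conditionally on $\mathbb G$ and $X_0$. The values $(y_z(w))_{z\in Z_0,\,w\in X}$ are asymptotically jointly uniform over $R$. The cross entries are asymptotically jointly uniform over $R$ and independent of the labels.*

*Proof.* We first show that w.h.p. no non-trivial combination

$$x=\sum_{z\in Z_0}b_zy_z+\sum_{w\in X}b_wg_w\pmod p$$

is $\varepsilon_0$-sparse. The vector $\mathbb Ax$ is supported on $X\cup Z$. It is orthogonal to the necklace vectors, each of which meets $X\cup Z$ only in its vertex of $Z_1$. So $\mathbb Ax$ is supported on $X\cup X_0$. If $x$ is sparse, Proposition 2.3 puts it in the span of the necklace vectors. Then $b_w=(\mathbb Ax)_w=0$ and $b_z=x_z=0$, as required.

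Reveal the sampled edges one at a time. Before the $t$th edge, combine the $y_z$ with $z\in Z_0$ and the columns $g_w$ of the earlier endpoints. They form an approximate kernel vector with values in $\Gamma=R^{a+2(t-1)}$. Since $p\nmid\mathfrak d$, Proposition 2.2 shows that its edge law is within $o(1)$ of the uniform law on $\Lambda^2$ for a subgroup $\Lambda$.

A proper subgroup is annihilated by a non-zero homomorphism $\Gamma\to\mathbb F_p$, which would give a sparse combination. Hence $\Lambda=\Gamma$. By induction on $t$, the values $y_z(w)$ and the cross entries are asymptotically jointly uniform.

For independence from the labels we use the four-cycle criterion for quasirandomness [7]. By Fourier inversion, it suffices to consider a non-trivial character of the cross entries, multiplied by the indicator of any prescribed labels. We must show that its expectation is $o(1)$.

Choose two sampled edges $\mathbf e,\mathbf f$ such that the factor $\chi(\mathbf e,\mathbf f)$ of the character belonging to their cross entries is non-trivial. Fix all other edges. The expectation becomes $\mathbb E[\chi(\mathbf e,\mathbf f)\phi(\mathbf e)\phi'(\mathbf f)]$ with $|\phi|,|\phi'|\le1$. Two applications of Cauchy–Schwarz bound the fourth power of its absolute value by

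$$\mathbb E\big[\chi(\mathbf e,\mathbf f)\,\overline{\chi(\mathbf e',\mathbf f)}\,\overline{\chi(\mathbf e,\mathbf f')}\,\chi(\mathbf e',\mathbf f')\big],$$

where the four edges are independent. This is $o(1)$, because their cross entries are asymptotically uniform. ∎

### 7.4. The cokernel

By (7.1), $\mathbb A'$ is the Schur complement of $J$ in $\left(\begin{smallmatrix}\mathbb A&B\\B^\top&J\end{smallmatrix}\right)$. Pivot instead on the block of $\mathbb A$ outside $Z$. In the resulting Schur complement, the rows and columns indexed by $Z_1$ vanish w.h.p. Therefore

$$\operatorname{cok}\mathbb A'\otimes R\cong R^{s_p}\oplus\operatorname{cok}\begin{pmatrix}E&Y\\Y^\top&S\end{pmatrix},\tag{7.2}$$

where

$$E=(y_z^\top\mathbb Ay_{z'})_{z,z'\in Z_0}\equiv0\bmod p,\qquad Y=(y_z^\top B)_{z\in Z_0},\qquad S=J-B^\top gB.$$

By Lemma 7.1, the $a\times2r$ matrix $Y$ is asymptotically uniform. It is a function of the labels.

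Every entry of $S$ above the diagonal contains, with coefficient $\pm1$, a cross entry that occurs in no other entry on or above the diagonal. Every diagonal entry contains such a cross entry with coefficient two. For example,

$$S_{11}=-g_{u_1u_1}-g_{u_2u_2}+2g_{u_1u_2}.$$

So for odd $p$, the matrix $S$ is asymptotically a uniform symmetric matrix independent of $Y$. Over $\mathbb F_2$ the matrix $g$ is alternating, and the same conclusion holds with a uniform alternating matrix. At a cost of $o(1)$ in total variation, we take these laws to be exact.

With probability at least $1-p^{k_0-2r}$, the matrix $Y$ has rank $a$ modulo $p$. Change basis in $R^{2r}$ so that $Y=(I_a\ 0)$. This preserves the law of $S$. Let $S'$ and $S''$ be its diagonal blocks of sizes $a$ and $2r-a$.

The block $\left(\begin{smallmatrix}E&I_a\\I_a&S'\end{smallmatrix}\right)$ is invertible, because $E\equiv0\bmod p$. Its Schur complement in (7.2) is $S''$ minus a symmetric matrix independent of $S''$. That matrix is alternating when $p=2$. So the Schur complement is a uniform symmetric, respectively alternating, matrix of size $2r-a$. For $p=2$ the rank of $\mathbb A$ is even, whence $2r-a\equiv n-s_2\bmod2$.

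The graph $\mathbb G'$ has the law of $\mathbb G$. Letting $n\to\infty$, then $r\to\infty$, and then $\xi\to0$ proves (ii) for one prime.

For finitely many odd primes, use the same sampled edges for all of them. In Lemma 7.1, apply Proposition 2.2 to the product of the corresponding groups $\Gamma$. A subgroup of this product is the product of its Sylow subgroups, so it is again the whole group. The matrices $S$ for the different primes are therefore asymptotically independent given the labels, and so are the final Schur complements. ∎
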